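\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,array}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Zb}{\overline{\mathbf Z}_p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}

\title[CM TRACES AND CENTRAL VALUES]{CM TRACES, WINDING ELEMENTS, AND CENTRAL VALUES AT PRIME-POWER LEVEL}
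\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $f$ be a newform of weight $2k$ on $\Gamma_0(p^m)$. We prove that for every
prime $p\le23$, with no restriction on $k$ or $m$, the central value $L(f,k)$
is nonzero whenever the root number is $+1$. When the root number is $-1$, an
explicit imaginary quadratic twist has nonzero central value.

The proof rests on an identity valid in every even weight, at every level, and
for every prime $p$. It equates ratios of twisted central values of $f$ with
squares of ratios of CM traces of the $p$-adic modular function
$\sum_{p\nmid n}a_n(f)n^{-k}q^n$. In weight two this follows from the theorems
of Gross--Zagier and Kolyvagin--Logachev. We rewrite it as an integral relation
between winding elements and transport it to higher weight by congruences.
A single nonzero trace modulo $p$ then gives nonvanishing throughout a
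congruence class of newforms. For $p\le23$ we exhibit such a trace in every
class.
\end{abstract}
\maketitle

\section{Introduction}
For a newform $f=\sum a_nq^n\in S_{2k}(\Gamma_0(N))$, a fundamental
discriminant $D$, and a prime $p$, put
\begin{equation}\label{eq:LF}
L(f,D,s)=\sum_{n\ge1}\chi_D(n)a_nn^{-s},\qquad
F_f=\sum_{p\nmid n}\frac{a_n}{n^k}\,q^n.
\end{equation}
We allow $D=1$, and write $\varepsilon(f)$ for the root number of
$L(f,s)=L(f,1,s)$. If $\varepsilon(f)=-1$, then $L(f,k)=0$. The converse is
false in general, as elliptic curves of rank two show. The problem considered
here is to prove the converse for every member of a family in which both the
weight and the level are unbounded.

\begin{theorem}[Central nonvanishing at prime-power level]\label{thm:main}
Let $p\le23$ be prime, let $k\ge1$ and $m\ge0$, and let $f$ be a newform in
$S_{2k}(\Gamma_0(p^m))$. Then
\[
L(f,k)\ne0\quad\Longleftrightarrow\quad\varepsilon(f)=+1.
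\]
If $\varepsilon(f)=-1$, then $L(f,d,k)\ne0$ for a discriminant $d$ listed
under $p$ below:
\begin{equation}\label{eq:dlist}
\begin{array}{c|ccccccccc}
p&2&3&5&7&11&13&17&19&23\\ \hline
d&-7&-11&-19&-3&-7&-3\text{ or }{-43}&-19&-3&-7
\end{array}
\end{equation}
\end{theorem}

We deduce this from a statement with no restriction on the level or the prime.
Write $N=Mp^m$ with $p\nmid M$. Fix an isomorphism
$\CC\simeq\overline\Q_p$, which is omitted from the notation, and let $\fm$
be the maximal ideal of $\Zb$. Call $D$ \emph{admissible} if it is squarefree,
$D\equiv1\pmod4$, and $\chi_D(\ell)=1$ for all primes $\ell\mid Mp$. The root
number of $L(f,D,s)$ is then $\varepsilon(f)\sgn D$. A pair $(D,D_0)$ is
admissible if $D$ and $D_0$ are admissible, coprime, and of opposite signs.

An admissible pair determines the field $K=\Q(\sqrt{DD_0})$ and a genus
character $\chi$ of its class group. Put $u=|\mathcal O_K^\times|/2$, and choose
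an ideal $\fM$ with $\mathcal O_K/\fM\simeq\Z/M$. The series $F_f$ is a rigid
analytic function on the ordinary locus of $X_0(M)$, and we define
\begin{equation}\label{eq:trace}
\Tr_{D,D_0}(F_f)=\frac1u\sum_{[\fa]\in\operatorname{Cl}(K)}
\chi(\fa)\,F_f\bigl(\CC/\fa,\ \fa\fM^{-1}/\fa\bigr).
\end{equation}
This trace is symmetric in $D$ and $D_0$.

\begin{theorem}[Trace identity in every weight]\label{thm:identity}
Let $f\in S_{2k}(\Gamma_0(Mp^m))$ be a newform, and let $(D_1,D_0)$ and
$(D_2,D_0)$ be admissible. Then
\begin{equation}\label{eq:identity}
\boxed{\;
\Tr_{D_2,D_0}(F_f)^2\,|D_1|^{1/2}L(f,D_1,k)
=\Tr_{D_1,D_0}(F_f)^2\,|D_2|^{1/2}L(f,D_2,k).\;}
\end{equation}
\end{theorem}

\begin{theorem}[Nonvanishing throughout a congruence class]\label{thm:criterion}
Let $f\in S_{2k}(\Gamma_0(Mp^m))$ be a newform and let $(D,D_0)$ be admissible.
\begin{enumerate}
\item If $\Tr_{D,D_0}(F_f)\ne0$ and $\varepsilon(f)=\sgn D$, then
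$L(f,D,k)\ne0$.
\item Suppose that $\Tr_{D,D_0}(F_f)\not\equiv0\pmod\fm$. Then
$L(f',D,k')\ne0$ for every newform $f'\in S_{2k'}(\Gamma_0(Mp^{m'}))$ with
$F_{f'}\equiv F_f\pmod\fm$ and $\varepsilon(f')=\sgn D$. Here $k'$ and $m'$
are arbitrary.
\end{enumerate}
\end{theorem}

These two theorems assume neither ordinarity nor residual irreducibility,
and they allow $p=2$. This matters for Theorem~\ref{thm:main}, where
$a_p=0$ as soon as $m\ge2$, and where every residual representation is
reducible if $p\le7$.

Section~\ref{sec:padic} represents the traces by Hecke operators.
Section~\ref{sec:two} treats weight two, and Sections~\ref{sec:symbols}
and~\ref{sec:proof} pass to arbitrary weight. Sections~\ref{sec:residual}
and~\ref{sec:table} reduce Theorem~\ref{thm:main} to a finite calculation
modulo $p$ and carry it out.

\subsection{Relation to nonvanishing and Heegner point results}
At level one, Conrey and Farmer \cite{CF} related central nonvanishing to
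the irreducibility of Hecke polynomials and verified it through weight $500$.
Mollified moments give nonvanishing for a positive proportion of forms; see
Iwaniec--Sarnak \cite{IS}, Luo \cite{Luo}, and Balkanova--Frolenkov \cite{BF1}
for the weight aspect, and \cite{BF2} for prime-power level.
Theorem~\ref{thm:main} applies to each individual form.

The relation of CM values of $F_f$ to Heegner points and cycles is due to
Bertolini--Darmon--Prasanna \cite{BDP}, with an extension by
Liu--Zhang--Zhang \cite{LZZ}. Kriz \cite{Kriz} and Kriz--Li \cite{KL} used
congruences of $q$-expansions to show that such values are nonzero, and we
use their idea here. In weight two the Gross--Zagier formula converts this
information into nonvanishing of complex $L$-functions. In higher weight the
same argument would need a nondegeneracy of the height pairing which is not
known. Theorem~\ref{thm:identity} avoids that pairing.

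The identity is a squared $p$-adic counterpart of the Gross--Kohnen--Zagier
theorem \cite{GKZ}, whose variation in ordinary families was studied by
Longo--Nicole \cite{LN}. Trading weight for $p$-power level in modular symbols
goes back to Shimura, Hida, and Ash--Stevens \cite{AS}. Recursions modulo $p$
for Taylor coefficients at CM points were used for nonvanishing by
O'Sullivan--Risager \cite{OR}.

\section{Ordinary loci, CM traces, and coefficient functionals}\label{sec:padic}
Let $U$ be the affinoid subdomain of $X_0(M)$ over $\Q_p$ consisting of the
points with ordinary or cuspidal reduction. Its reduction is smooth and
geometrically irreducible. Functions on $U$ are allowed coefficients in a
finite extension of $\Q_p$. The multiplicative subgroup of order $p^r$
defines a section
\[
s_r:U\longrightarrow X_0(Mp^r)^{\mathrm{rig}}.
\]
It identifies $U$ with an affinoid subdomain and preserves the cusp $\infty$
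and its parameter $q$; see \cite{Katz73}. We write $\theta=q\,d/dq$, and define
$F_h$ by \eqref{eq:LF} for any cusp form $h$ of weight $2k$.

\begin{lemma}\label{lem:function}
For $h\in S_{2k}(\Gamma_0(Mp^r))$, the series $F_h$ is the expansion of a rigid
function on $U$. For every rigid function $F$ on $U$ and every $x\in U$,
\begin{equation}\label{eq:sup}
|F(x)|_p\le\sup_n|a_n(F)|_p.
\end{equation}
\end{lemma}
\begin{proof}
We use Katz's Banach space of $p$-adic modular functions, that is, functions
on the Igusa tower over $U$ \cite[Chapter V]{Katz76}, \cite[Chapter I]{Gouvea}.
Its norm is the supremum norm of the $q$-expansion. It contains $h$ as an
element of weight $2k$, and $\theta$ acts on it, raising weights by two. The
elements $\theta^{(p-1)p^j-k}h$ have weight $2(p-1)p^j$ and converge to $F_h$
as $j\to\infty$. Thus $F_h$ is invariant under $\Z_p^\times$, and so is a
function on $U$.

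For \eqref{eq:sup}, scale $F\ne0$ to have supremum norm one on $U$. Its
reduction is a nonzero function on an irreducible smooth curve, and therefore
has a nonzero expansion at $\infty$.
\end{proof}

For an admissible pair the prime $p$ splits in $K$, so the points in
\eqref{eq:trace} lie in $U$. Also $u=1$ unless $K=\Q(\sqrt{-3})$, in which case
$u=3$ and $p\ne3$. Hence
\begin{equation}\label{eq:bounded}
|\Tr_{D,D_0}(F)|_p\le\sup_n|a_n(F)|_p.
\end{equation}

\begin{lemma}[Integral representation of a trace]\label{lem:duality}
Let $W$ be a finite-dimensional space of rigid functions on $U$ with
$a_n(F)=0$ for all $F\in W$ and all $n$ divisible by $p$. There are
$c_n\in\Zb$, almost all zero, such that
\[
\Tr_{D,D_0}(F)=\sum_{p\nmid n}c_na_n(F)\qquad(F\in W).
\]
\end{lemma}
\begin{proof}
Work over a finite extension of $\Q_p$ over which $W$ and the CM points are
defined, with integers $\mathcal O$ and uniformizer $\varpi$. The module
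$W^\circ=W\cap\mathcal O[[q]]$ is a lattice in $W$. The functionals $a_n$ with
$p\nmid n$ have no common nonzero zero on $W^\circ/\varpi W^\circ$. By Nakayama's
lemma they generate $\operatorname{Hom}(W^\circ,\mathcal O)$, which contains
the trace by \eqref{eq:bounded}.
\end{proof}

\section{Heegner points and the identity in weight two}\label{sec:two}
Fix an admissible pair, and let $\fp$ be the prime of $K$ below $\fm$. For a
divisor $N'$ of $Mp^r$, let $\fN'$ be the divisor of $\fM\fp^r$ of norm $N'$,
and put
\[
x_\fa(N')=(\CC/\fa,\ \fa\fN'^{-1}/\fa)\in X_0(N').
\]
The multiplicative subgroup of order $p^r$ in $\CC/\fa$ is its
$\fp^r$-torsion. Together with admissibility, this gives
\begin{equation}\label{eq:compatible}
s_r(x_\fa(M))=x_\fa(Mp^r),\qquad\chi(\fN')=\chi_D(N')=1.
\end{equation}

Let $g$ be a weight-two newform of level $N_g\mid Mp^r$, and let $A_g$ be the
associated quotient of $J=J_0(N_g)$. Write $S_r[g]$ for the span in
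$S_2(\Gamma_0(Mp^r))$ of the forms $g(ez)$ with $e\mid Mp^r/N_g$. Define
$y_g(D,D_0)$ to be the $g$-component of
\[
\frac1u\sum_{[\fa]}\chi(\fa)\,[x_\fa(N_g)-\infty]
\in J(\overline\Q)\otimes\RR.
\]
Let $\log_g$ be the $p$-adic logarithm on $J$ attached to
$\omega_g=g\,dq/q$, extended linearly to $J(\overline\Q)\otimes\CC$. It is
Hecke equivariant, so it factors through the $g$-component.

\begin{lemma}[Traces as logarithms]\label{lem:log}
There is a linear functional $\kappa$ on $S_r[g]$, independent of the
admissible pair, such that
\[
\Tr_{D,D_0}(F_h)=\kappa(h)\log_gy_g(D,D_0)\qquad(h\in S_r[g]).
\]
\end{lemma}
\begin{proof}
We use the following result of \cite[Appendix A]{LZZ}. Suppose that $\phi$ is
a morphism from a curve over a $p$-adic field to an abelian variety with
potentially good or totally degenerate reduction, and that $\omega$ is an
invariant differential. On an affinoid subdomain with good reduction,
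$\log_\omega\circ\phi$ is a Coleman primitive of $\phi^*\omega$. In particular,
if the affinoid is geometrically connected, it differs by a constant from any
rigid primitive.

After a finite extension of the base field, every power of $A_g$ satisfies the
reduction hypothesis. Indeed, the Hecke field has degree $\dim A_g$ and acts
on the rational character group of the toric part of the semistable reduction,
so that torus has dimension $0$ or $\dim A_g$.

The series $\sum_{p\nmid n}a_n(h)q^n$ belongs to $S_{r+2}[g]$. Write it as
$\sum_eb_eg(ez)$, and let $\pi_e:X_0(Mp^{r+2})\to X_0(N_g)$ be induced by
$z\mapsto ez$. Comparison of $q$-expansions gives
\[
dF_h=s_{r+2}^*\sum_e\frac{b_e}{e}\,\pi_e^*\omega_g.
\]
Apply the quoted result to the map $x\mapsto([\pi_ex-\infty])_e$ into a
power of $A_g$. Both primitives vanish at $\infty$, so
\[
F_h(x)=\sum_e\frac{b_e}{e}\log_g[\pi_es_{r+2}(x)-\infty]\qquad(x\in U).
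\]
Now $\pi_e(x_\fa(Mp^{r+2}))=x_{\fa\mathfrak e^{-1}}(N_g)$, where
$\mathfrak e$ is the divisor of $\fM\fp^{r+2}$ of norm $e$. Sum against
$\chi$ and use \eqref{eq:compatible}. This proves the lemma with
$\kappa(h)=\sum_eb_e/e$.
\end{proof}

We next need three published facts. First, the Gross--Zagier formula for a
genus character \cite[Theorem I.6.3]{GZ} reads
\begin{equation}\label{eq:GZ}
\widehat h\bigl(y_g(D,D_0)\bigr)
=c_g\,|DD_0|^{1/2}\,
\frac{d}{ds}\Bigl(L(g,D,s)L(g,D_0,s)\Bigr)\Big|_{s=1}.
\end{equation}
Here $\widehat h$ is the absolute N\'eron--Tate height, which is positive
definite, and $c_g>0$ depends only on $g$. The class number and the unit index
in the original formula are absorbed by the use of the absolute height and
by the factor $1/u$ in $y_g$.

Second, $\operatorname{Gal}(\overline\Q/K)$ acts on $y_g(D,D_0)$ through
$\chi$, and complex conjugation acts by
$-\varepsilon(g)\chi(\fN_g)=-\varepsilon(g)$. This follows from the formulas
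for the Galois and Fricke actions in \cite[\S\S4--5]{Gross} and the fact that
$[0-\infty]$ is torsion.

Third, if $g'$ is a weight-two newform with trivial character and $L(g',s)$
has a simple zero at $s=1$, then $A_{g'}(\Q)\otimes\Q$ has dimension one over
the Hecke field. This is the theorem of Gross--Zagier and Kolyvagin--Logachev
\cite{KoLo}; see \cite[Theorem A]{Zhang}.

\begin{proposition}[Weight-two proportionality]\label{prop:two}
Let $(D_1,D_0)$ and $(D_2,D_0)$ be admissible, and put
\[
l_i=\log_gy_g(D_i,D_0),\qquad\Lambda_i=|D_i|^{1/2}L(g,D_i,1).
\]
Then $l_2^2\Lambda_1=l_1^2\Lambda_2$.
\end{proposition}
\begin{proof}
If $\varepsilon(g)=\sgn D_0$, both $\Lambda_i$ vanish by the functional
equation. Assume that $\varepsilon(g)=-\sgn D_0$, so that $L(g,D_0,1)=0$.
With $y_i=y_g(D_i,D_0)$, equation \eqref{eq:GZ} becomes
\begin{equation}\label{eq:heights}
\widehat h(y_i)=c_g|D_0|^{1/2}L'(g,D_0,1)\,\Lambda_i.
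\end{equation}
If $L'(g,D_0,1)=0$, then $y_1=y_2=0$ and $l_1=l_2=0$.

Suppose that $L'(g,D_0,1)\ne0$. The character $\chi_{D_0}$ restricts to the
genus character on the absolute Galois group of $\Q(\sqrt{D_iD_0})$, and takes
the value $-\varepsilon(g)$ on complex conjugation. By the second fact above,
$y_1$ and $y_2$ both lie in the $\chi_{D_0}$-eigenspace of the $g$-component
of $J(\overline\Q)\otimes\RR$. By the third fact, applied to
$g\otimes\chi_{D_0}$, this space is a real line. Write $y_i=\lambda_iy$ for a
generator $y$. Then $l_i=\lambda_i\log_gy$, while \eqref{eq:heights} gives
$\Lambda_i=c\lambda_i^2$ with $c$ independent of $i$.
\end{proof}

\section{Winding elements and the change of weight}\label{sec:symbols}
Let $\mathcal M_r$ be the group of $\Gamma_0(Mp^r)$-coinvariants of the
degree-zero divisors on $\mathbf P^1(\Q)$. It is generated by the modular
symbols $\{\alpha,\beta\}$. The kernel of
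\begin{equation}\label{eq:tohomology}
\mathcal M_r\longrightarrow H_1(X_0(Mp^r),\mathrm{cusps};\Z)
\end{equation}
is generated by classes of elliptic elements, and so is killed by $6$. For
$p\nmid n$, the operator $T_n$ acts through the matrices
\begin{equation}\label{eq:hecke}
\begin{pmatrix}a&b\\0&c\end{pmatrix},\qquad
ac=n,\quad a>0,\quad(a,M)=1,\quad0\le b<c.
\end{equation}
For admissible $D$, define the twisted winding element
\[
e_D=\sum_{a\bmod|D|}\chi_D(a)\{a/|D|,\infty\},\qquad e_1=\{0,\infty\}.
\]
Fix once and for all a prime $\ell\nmid Mp$.

\begin{proposition}[An integral relation between winding elements]\label{prop:winding}
Let $(D_1,D_0)$ and $(D_2,D_0)$ be admissible. Suppose that $t_1,t_2$ are
$\Zb$-linear combinations of the $T_n$ with $p\nmid n$, and that
\[
a_1(t_ih)=\Tr_{D_i,D_0}(F_h)\qquad\bigl(h\in S_2(\Gamma_0(Mp^r))\bigr).
\]
Then, in $\mathcal M_r\otimes\Zb$,
\begin{equation}\label{eq:winding}
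6\,(T_\ell-\ell-1)\bigl(t_2^2e_{D_1}-t_1^2e_{D_2}\bigr)=0.
\end{equation}
\end{proposition}
\begin{proof}
Put $x=t_2^2e_{D_1}-t_1^2e_{D_2}$. We first show that $\int_xh\,dz=0$ for
every cusp form $h$ of weight two. We may assume $h\in S_r[g]$, and use the
notation of Proposition~\ref{prop:two}.

The space $S_r[g]$ is stable under all Hecke operators, including those at
primes dividing $Mp$. By Lemma~\ref{lem:log},
\[
a_n(t_ih)=a_1(t_iT_nh)=l_i\,\kappa(T_nh)\qquad(n\ge1).
\]
Thus there is an endomorphism $t$ of $S_r[g]$ with $t_i=l_it$ for $i=1,2$.
If $l_1=l_2=0$, take $t=0$. Next, the Gauss sum of $\chi_D$ is $\sqrt D$,
and $\chi_{D_i}(e)=1$ for $e\mid Mp^r$. Since $D_1$ and $D_2$ have the same
sign,
\[
\int_{e_{D_i}}g(ez)\,dz=\frac{C}{e}\,\Lambda_i
\]
with $C$ independent of $i$ and $e$. Hence
$\int_{e_{D_i}}h\,dz=\kappa'(h)\Lambda_i$ for a functional $\kappa'$
independent of $i$, and
\[
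\int_xh\,dz=\kappa'(t^2h)\bigl(l_2^2\Lambda_1-l_1^2\Lambda_2\bigr)=0.
\]

Every cusp $a/|D_i|$ is equivalent to $0$, and $T_\ell$ multiplies the cusps
$0$ and $\infty$ by $\ell+1$. Therefore $(T_\ell-\ell-1)x$ defines a class in
absolute homology. This class lies in the eigenspace of
$z\mapsto-\bar z$ with sign $\sgn D_1$. Over $\CC$, that eigenspace is in
perfect duality with $S_2(\Gamma_0(Mp^r))$, so the class is zero. The target of
\eqref{eq:tohomology} is free, its kernel is killed by $6$, and $\Zb$ is flat
over $\Z$. This gives \eqref{eq:winding}.
\end{proof}

\begin{lemma}[The central period as a weight-two symbol]\label{lem:weight}
Let $f\in S_{2k}(\Gamma_0(Mp^m))$ be a newform. There is a constant
$C_f\ne0$ with the following property. For every $\nu\ge m$ there is a
homomorphism $\psi_\nu:\mathcal M_{2\nu}\to\Zb/p^\nu$ such that
\begin{align}
\psi_\nu(T_nx)&=n^{1-k}a_n(f)\,\psi_\nu(x)&&(p\nmid n),\label{eq:psiT}\\
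\psi_\nu(e_D)&\equiv C_f\sqrt D\,L(f,D,k)&&(D\text{ admissible}).\label{eq:psie}
\end{align}
\end{lemma}
\begin{proof}
For $H\in\Z_{(p)}[X,Y]$ homogeneous of degree $2k-2$, put
\[
\Phi(\alpha,\beta;H)=C\int_\alpha^\beta f(z)H(z,1)\,dz.
\]
By Manin's continued-fraction argument, these integrals span a finitely
generated $\Z_{(p)}$-module. Choose $C\ne0$ so that all values of $\Phi$ lie in
$\Zb$. For an integral matrix $\gamma$ of positive determinant $n$ prime to
$p$, with automorphy factor $j(\gamma,z)$, a change of variable gives
\begin{equation}\label{eq:change}
\Phi(\gamma\alpha,\gamma\beta;H\circ\gamma^{-1})
=C\int_\alpha^\beta n\,j(\gamma,z)^{-2k}f(\gamma z)H(z,1)\,dz.
\end{equation}
Take $H_0=(XY)^{k-1}$. If $\gamma$ is diagonal modulo $p^\nu$, then
\begin{equation}\label{eq:H0}
H_0\circ\gamma^{-1}\equiv n^{1-k}H_0\pmod{p^\nu}.
\end{equation}
Define
\[
\psi_\nu\{\alpha,\beta\}=\Phi(p^\nu\alpha,p^\nu\beta;H_0)\bmod p^\nu.
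\]
Conjugation by $z\mapsto p^\nu z$ carries $\Gamma_0(Mp^{2\nu})$ to matrices in
$\Gamma_0(Mp^\nu)$ which are diagonal modulo $p^\nu$. These fix $f$, so
\eqref{eq:change} and \eqref{eq:H0} show that $\psi_\nu$ is well defined on
$\mathcal M_{2\nu}$.

The same conjugation replaces $b$ by $p^\nu b$ in \eqref{eq:hecke}. The new
matrices are diagonal modulo $p^\nu$, and they still represent $T_n$ on $f$
because $p\nmid c$. Summing \eqref{eq:change} over them gives
\[
n^{1-k}\psi_\nu(T_nx)=n^{2-2k}a_n(f)\psi_\nu(x),
\]
which is \eqref{eq:psiT}.

Finally, put $\alpha_a=p^\nu a/|D|$. Since
$H_0\equiv((X-\alpha_aY)Y)^{k-1}\pmod{p^\nu}$,
\begin{align*}
\psi_\nu(e_D)
&\equiv C\sum_a\chi_D(a)\int_0^{i\infty}f(z+\alpha_a)z^{k-1}\,dz\\
&=C\,\chi_D(p)^\nu\sqrt D\,\frac{i^k\Gamma(k)}{(2\pi)^k}\,L(f,D,k).
\end{align*}
As $\chi_D(p)=1$, this proves \eqref{eq:psie}.
\end{proof}

\section{The trace identity and the nonvanishing criterion}\label{sec:proof}
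\begin{proof}[Proof of Theorem~\ref{thm:identity}]
Fix $\nu\ge m$, and write $\tau_i=\Tr_{D_i,D_0}(F_f)$. Apply
Lemma~\ref{lem:duality} to the span of $F_f$ and all $F_h$ with
$h\in S_2(\Gamma_0(Mp^{2\nu}))$. We obtain $c_{i,n}\in\Zb$ representing
$\Tr_{D_i,D_0}$ on this space. Put
\[
t_i=\sum_{p\nmid n}\frac{c_{i,n}}n\,T_n.
\]
Then $a_1(t_ih)=\sum c_{i,n}a_n(F_h)=\Tr_{D_i,D_0}(F_h)$, so
Proposition~\ref{prop:winding} applies with $r=2\nu$. Extend $\psi_\nu$
linearly over $\Zb$. By \eqref{eq:psiT},
\[
\psi_\nu(t_ix)=\sum_nc_{i,n}\frac{a_n(f)}{n^k}\,\psi_\nu(x)=\tau_i\psi_\nu(x).
\]
Applying $\psi_\nu$ to \eqref{eq:winding} therefore shows that
\[
6C_f\bigl(\ell^{1-k}a_\ell(f)-\ell-1\bigr)
\Bigl(\tau_2^2\sqrt{D_1}\,L(f,D_1,k)-\tau_1^2\sqrt{D_2}\,L(f,D_2,k)\Bigr)
\]
belongs to $p^\nu\Zb$. This number does not depend on $\nu$, so it is zero.
Deligne's bound gives $|\ell^{1-k}a_\ell(f)|\le2\sqrt\ell<\ell+1$. Hence the
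last factor vanishes. Since $D_1$ and $D_2$ have the same sign,
\eqref{eq:identity} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
We use the theorem of Waldspurger and Friedberg--Hoffstein
\cite[Theorem B]{FH}: if $f\otimes\chi_D$ has root number $+1$ and $S$ is a
finite set of places, there is a quadratic character $\chi_{D'}$ with the same
local components as $\chi_D$ on $S$ and with $L(f,D',k)\ne0$.

Let $S$ consist of $\infty$ and the primes dividing $2MpD_0$. Then $(D',D_0)$
is admissible. With $D_1=D$ and $D_2=D'$, the right side of
\eqref{eq:identity} is nonzero. Thus $L(f,D,k)\ne0$, proving (1).

In (2), the bound \eqref{eq:bounded} gives
$\Tr_{D,D_0}(F_{f'})\equiv\Tr_{D,D_0}(F_f)\not\equiv0\pmod\fm$. Apply (1)
to $f'$.
\end{proof}

\begin{remark}[Where integrality enters]
The operators $t_i$ change with $\nu$. What permits the passage to the limit
is that their coefficients stay in $\Zb$ and that their eigenvalues on
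$\psi_\nu$ are the fixed numbers $\tau_i$. Heights are used only for points
on Jacobians.
\end{remark}

\section{Residual eigenforms and their values at CM points}\label{sec:residual}
From now on $M=1$ and $p\le23$. The reduction $\overline F_f$ of $F_f$ modulo
$\fm$ is a rational function of $j$, regular at the ordinary points. Each
discriminant in \eqref{eq:dlist} is admissible for its prime and has class
number one. The corresponding singular moduli are
\begin{equation}\label{eq:j}
j_{-3}=0,\quad j_{-7}=-15^3,\quad j_{-11}=-32^3,\quad
j_{-19}=-96^3,\quad j_{-43}=-960^3.
\end{equation}
Thus $\Tr_{1,d}(F_f)=F_f(j_d)/u$. We normalize $E_w$ to have constant term $1$.

\begin{lemma}[The finite list]\label{lem:list}
Let $f\in S_{2k}(\Gamma_0(p^m))$ be a newform. If $p\le3$, then
$\overline F_f=1/j$. If $5\le p\le23$, then $\overline F_f$ is a nonzero
multiple of the reduction of $\theta^ih$, where
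\begin{enumerate}
\item $h=E_w$ with $w$ even and $2\le w\le(p+1)/2$, or $h$ is a normalized
cuspidal eigenform of level one and weight $w\le p+1$;
\item $1\le i\le p-1$ and $w+2i\equiv0\pmod{p-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\omega$ be the mod $p$ cyclotomic character, and let $\rho$ be the
twist by $\omega^{-k}$ of the semisimple residual representation of $f$. It is
unramified outside $p$ and has determinant $\omega^{-1}$. Its trace at a
Frobenius element at $\ell\ne p$ is $a_\ell(\overline F_f)$. By the Hecke
recursions, $\rho$ determines $\overline F_f$.

For $p=2,3$, the theorems of Tate \cite{Tate} and Serre \cite[p.~710]{Serre}
say that $\rho$ is reducible. It is therefore $1\oplus\omega$. The same holds
for $f=\Delta$, and $\tau(p)\equiv0\pmod p$, so $F_f\equiv\Delta$. Since
$E_4\equiv1\pmod p$, we have $\Delta\equiv1/j$.

Let $p\ge5$. Multiplied by a power of the Hasse invariant, $\overline F_f$ is
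a mod $p$ eigenform of level one. Up to a twist by a power of $\omega$, every
such system of eigenvalues occurs in weight at most $p+1$
\cite[Theorem 3.4]{Edixhoven}, and it lifts to characteristic zero. So either
$\rho$ is the twist by some $\omega^i$ of the representation of a cusp form
as in (1), or $\rho=\omega^\alpha\oplus\omega^\beta$.

In the second case $\beta-\alpha$ is odd. After exchanging $\alpha$ and
$\beta$ if necessary, $\beta-\alpha\equiv w-1\pmod{p-1}$ with $w$ even and
$2\le w\le(p+1)/2$. Taking $i\equiv\alpha$ in $[1,p-1]$, we find
\[
F_f\equiv\sum_{n\ge1}n^i\sigma_{w-1}(n)q^n=-\frac{B_w}{2w}\,\theta^iE_w.
\]
The constant is a $p$-adic unit in the stated range. In both cases the
congruence in (2) follows by comparing determinants.
\end{proof}

Let $p\ge5$, and write $E_{p-1}\equiv A(E_4,E_6)$ and
$E_{p+1}\equiv B(E_4,E_6)$, with $A,B\in\F_p[Q,R]$ isobaric. Recall from
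\cite{SD} that
\[
E_{p-1}\equiv1,\qquad E_{p+1}\equiv E_2,\qquad
B=-4R\,\partial_QA-6Q^2\,\partial_RA.
\]
For $p=5,7,11,13,17,19,23$ the polynomial $A$ is, respectively,
\begin{gather*}
Q,\qquad R,\qquad QR,\qquad6Q^3+8R^2,\\
8Q^4+10QR^2,\qquad8Q^3R+12R^3,\qquad10Q^4R+14QR^3.
\end{gather*}
A \emph{starting point} for an ordinary $j_0\in\F_p$ is a triple
$(P_0,Q_0,R_0)\in\F_p^3$ with
\[
j_0=\frac{1728Q_0^3}{Q_0^3-R_0^2},\qquad P_0=\frac{B(Q_0,R_0)}{A(Q_0,R_0)}.
\]
It determines polynomials $P,Q,R,\delta\in\F_p[t]$ of degree less than $p$,
with constant terms $P_0,Q_0,R_0,1$, by Ramanujan's equations modulo $t^{p-1}$:
\begin{equation}\label{eq:ode}
P'=\frac{P^2-Q}{12},\qquad Q'=\frac{PQ-R}3,\qquad
R'=\frac{PR-Q^2}2,\qquad\delta'=P\delta.
\end{equation}
Modulo $t^p$, $\delta$ is a nonzero constant multiple of $Q^3-R^2$, because
they satisfy the same linear equation.

\begin{lemma}[Evaluation by Ramanujan's equations]\label{lem:evaluate}
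Let $h$ and $i$ be as in Lemma~\ref{lem:list}, and regard $h$ as a polynomial
in $E_2,E_4,E_6$. The function of $j$ with expansion $\theta^ih\bmod\fm$ is
nonzero at $j_0$ if and only if
\[
[t^i]\,h\bigl(P(t),Q(t),R(t)\bigr)\ne0.
\]
\end{lemma}
\begin{proof}
Ramanujan's identities give $\theta^ih=H(E_2,E_4,E_6)$, where $H$ is the
$i$th derivative of $h$ along the vector field \eqref{eq:ode}. It is isobaric
of weight $w+2i=a(p-1)$ for an integer $a$. The expression
$H(B/A,Q,R)/A^a$ has weight zero, so it is a rational function of $j$, and its
$q$-expansion is $\theta^ih\bmod\fm$. Its value at $j_0$ is
\[
\frac{H(P_0,Q_0,R_0)}{A(Q_0,R_0)^a}
=\frac{i!}{A(Q_0,R_0)^a}\,[t^i]\,h\bigl(P(t),Q(t),R(t)\bigr).
\]
Since $i<p$, the first factor on the right is nonzero.
\end{proof}

\section{Exact certificates for the primes up to \texorpdfstring{$23$}{23}}\label{sec:table}
\begin{proposition}[A unit trace in every class]\label{prop:unit}
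For every newform $f\in S_{2k}(\Gamma_0(p^m))$ with $p\le23$, there is a $d$
listed under $p$ in \eqref{eq:dlist} such that $\overline F_f(j_d)\ne0$.
\end{proposition}
\begin{proof}
For $p\le3$ we have $\overline F_f=1/j$, and there is nothing to check.
For $p\ge5$, each $h$ in Lemma~\ref{lem:list} comes with two exponents
$i_1<i_2$, differing by $(p-1)/2$. Solving \eqref{eq:ode} gives the following
table. Each entry lists the coefficients of $t^{i_1}$ and $t^{i_2}$ in the
series in the first column.
\begin{center}\small
\setlength{\tabcolsep}{3.5pt}
\begin{tabular}{lc*{7}{c}}
\toprule
$p$&&5&7&11&13&17&19&23\\
$d$&&$-19$&$-3$&$-7$&$-3$&$-19$&$-3$&$-7$\\
$P_0,Q_0,R_0$&$w$&2,1,2&0,0,1&3,6,3&0,0,10&11,12,12&0,0,17&3,13,12\\
\midrule
$P$&2&4, 2&4, 5&2, 7&8, \textbf{0}&15, 8&4, 12&8, 11\\
$Q$&4&&2, 3&7, 9&11, 2&11, 12&2, 3&11, 20\\
$R$&6&&&6, 9&5, 8&12, 8&3, 15&1, 14\\
$Q^2$&8&&&&&6, 11&8, 12&22, 9\\
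$QR$&10&&&&&&12, 1&7, 9\\
$4Q^3-3R^2$&12&&&&&&&8, 9\\
\midrule
$\delta$&12&&&3, 3&12, 5&2, 7&16, 3&1, 4\\
$Q\delta$&16&&&&&7, 9&7, 5&5, 1\\
$R\delta$&18&&&&&14, 2&8, 9&22, 22\\
$Q^2\delta$&20&&&&&&15, 5&5, 8\\
$QR\delta$&22&&&&&&&3, 8\\
$\delta^2$&24&&&&&&&18, 2\\
\bottomrule
\end{tabular}
\end{center}
The upper block contains the Eisenstein series, with
$E_{12}\equiv4E_4^3-3E_6^2\pmod{23}$. The lower block contains the cuspidal
eigenforms of weight at most $22$, followed by $\Delta^2$. By
Lemma~\ref{lem:evaluate}, only two cases need further comment.

The single zero occurs for $p=13$, $h=E_2$, and $i=11$. Here we use $d=-43$,
for which $(3,6,10)$ is a starting point. It gives $[t^{11}]P=5$.

For $p=23$ there are also the two eigenforms of weight $24$,
\[
E_4^3\Delta+c\Delta^2,\qquad c=-156\pm12\sqrt{144169}.
\]
Since $144169\equiv5$ is not a square modulo $23$, the reduction of $c$ does
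not lie in $\F_{23}$. The required coefficient has the form $x+cy$ with
$x,y\in\F_{23}$, and $y\ne0$ by the last row. It is therefore nonzero.
\end{proof}

For reference, we record the series behind the longer columns. At $p=17$ the
coefficients of $t^0,\ldots,t^{16}$ are
{\small
\begin{align*}
P&:\ 11,2,3,10,1,4,2,15,16,0,5,13,8,8,13,8,16,\\
Q&:\ 12,6,16,14,1,8,11,2,12,10,0,13,16,5,12,1,1,\\
R&:\ 12,11,13,6,5,12,13,9,10,14,14,0,12,8,10,7,10,\\
\delta&:\ 1,11,2,10,1,16,15,6,7,3,7,13,7,12,6,14,7.
\end{align*}}%
At $p=23$ the coefficients of $t^0,\ldots,t^{22}$ are
{\small
\begin{align*}
P&:\ 3,15,12,19,13,15,0,22,1,0,8,19,6,2,16,3,2,8,9,8,4,11,18,\\
Q&:\ 13,9,4,11,7,16,11,16,2,11,5,8,22,19,1,18,2,3,6,3,20,8,21,\\
R&:\ 12,14,20,19,12,15,3,13,1,11,11,12,22,15,13,19,17,2,2,14,3,22,20,\\
\delta&:\ 1,3,12,8,13,1,4,1,21,2,1,16,21,20,16,10,4,7,1,4,12,16,13.
\end{align*}}%
The three columns with $d=-3$ are reductions of the rational solution of
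\eqref{eq:ode} through $(0,0,36)$, for which
\[
P=\frac{t^2}{2!}-\frac{2t^5}{5!}+\frac{8t^8}{8!}-\frac{156t^{11}}{11!}
+\frac{2220t^{14}}{14!}-\frac{225024t^{17}}{17!}+O(t^{20}).
\]

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $d$ by Proposition~\ref{prop:unit}, so that $\Tr_{1,d}(F_f)$ is a
$p$-adic unit. If $\varepsilon(f)=+1$, apply Theorem~\ref{thm:criterion}(1)
with $(D,D_0)=(1,d)$ to obtain $L(f,k)\ne0$. If $\varepsilon(f)=-1$, then
$L(f,k)=0$ by the functional equation, and the choice $(D,D_0)=(d,1)$ gives
$L(f,d,k)\ne0$.
\end{proof}

\begin{corollary}[Integrality of twisted ratios]\label{cor:ratio}
Let $f$ be as in Theorem~\ref{thm:main}, with $\varepsilon(f)=+1$. Let $D>0$
be admissible and prime to the discriminants listed under $p$ in
\eqref{eq:dlist}. Then
\[
\frac{\sqrt D\,L(f,D,k)}{L(f,k)}\in\Zb,
\]
and its residue modulo $\fm$ depends only on $D$ and $\overline F_f$. For
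$p=2,3$ the residue is the same for all such $f$.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:identity}, the ratio equals
$\bigl(\Tr_{D,d}(F_f)/\Tr_{1,d}(F_f)\bigr)^2$, with $d$ as in
Proposition~\ref{prop:unit}. Use \eqref{eq:bounded} and Lemma~\ref{lem:list}.
\end{proof}

\section{A worked example and the scope of the method}
We check the normalization of Theorem~\ref{thm:identity} against a known
central value. Take $f=\Delta$, $p=11$, and $(D_0,D_1,D_2)=(-7,1,5)$. Then
$F_\Delta\equiv\theta^4\Delta\pmod{11}$. The singular modulus of discriminant
$-7$ reduces to $2$. Those of discriminant $-35$ are the roots of
\[
X^2+117964800X-134217728000\equiv(X-4)(X-10)\pmod{11}.
\]
The formula in the proof of Lemma~\ref{lem:evaluate} gives
\[
\overline F_\Delta(2)=2,\qquad\overline F_\Delta(4)=4,\qquad
\overline F_\Delta(10)=6.
\]
Thus $\Tr_{1,-7}\equiv2$ and $\Tr_{5,-7}\equiv\pm2$, so the ratio in
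Corollary~\ref{cor:ratio} must be congruent to $1$. On the other hand, the form
of weight $13/2$ attached to $\Delta$ is $q-56q^4+120q^5-\cdots$, and the
formula of Kohnen and Zagier \cite{KZ} gives
\[
\frac{\sqrt5\,L(\Delta,5,6)}{L(\Delta,6)}=\frac{120^2}{5^5}
=\frac{576}{125}\equiv1\pmod{11}.
\]

\begin{remark}[The bound on $p$]
The bound $23$ marks only the end of the calculation in
Section~\ref{sec:table}. For any prime there are finitely many reductions
$\overline F_f$, and Theorem~\ref{thm:criterion} applies to each one that has
a nonzero trace. Theorem~\ref{thm:main} cannot hold for every prime, since the
elliptic curve of conductor $389$ has root number $+1$ and rank two.
\end{remark}

\begin{remark}[Odd root number]
For $k=1$, a nonzero trace $\Tr_{1,d}(F_f)$ makes the Heegner point nonzero by
Lemma~\ref{lem:log}. Then \eqref{eq:GZ} shows that $L(f,s)$ vanishes to order
at most one at $s=1$, as in \cite{KL}. For $k>1$ and $\varepsilon(f)=-1$ our
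argument gives no information about $L'(f,k)$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AS}
A.~Ash and G.~Stevens, \emph{Modular forms in characteristic $\ell$ and special
values of their $L$-functions}, Duke Math. J. \textbf{53} (1986), 849--868.

\bibitem{BF2}
O.~Balkanova and D.~Frolenkov, \emph{Non-vanishing of automorphic $L$-functions
of prime power level}, Monatsh. Math. \textbf{185} (2018), 17--41.

\bibitem{BF1}
O.~Balkanova and D.~Frolenkov, \emph{Moments of $L$-functions and the
Liouville--Green method}, J. Eur. Math. Soc. \textbf{23} (2021), 1333--1380.

\bibitem{BDP}
M.~Bertolini, H.~Darmon and K.~Prasanna, \emph{Generalized Heegner cycles and
$p$-adic Rankin $L$-series}, Duke Math. J. \textbf{162} (2013), 1033--1148.

\bibitem{CF}
J.~B.~Conrey and D.~W.~Farmer, \emph{Hecke operators and the nonvanishing of
$L$-functions}, in Topics in Number Theory, Kluwer, 1999, 143--150.

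\bibitem{Edixhoven}
B.~Edixhoven, \emph{The weight in Serre's conjectures on modular forms},
Invent. Math. \textbf{109} (1992), 563--594.

\bibitem{FH}
S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for automorphic
$L$-functions on $\mathrm{GL}(2)$}, Ann. of Math. \textbf{142} (1995), 385--423.

\bibitem{Gouvea}
F.~Q.~Gouv\^ea, \emph{Arithmetic of $p$-adic Modular Forms}, Lecture Notes in
Math. \textbf{1304}, Springer, 1988.

\bibitem{Gross}
B.~H.~Gross, \emph{Heegner points on $X_0(N)$}, in Modular Forms (Durham, 1983),
Horwood, 1984, 87--105.

\bibitem{GKZ}
B.~Gross, W.~Kohnen and D.~Zagier, \emph{Heegner points and derivatives of
$L$-series. II}, Math. Ann. \textbf{278} (1987), 497--562.

\bibitem{GZ}
B.~H.~Gross and D.~B.~Zagier, \emph{Heegner points and derivatives of
$L$-series}, Invent. Math. \textbf{84} (1986), 225--320.

\bibitem{IS}
H.~Iwaniec and P.~Sarnak, \emph{The non-vanishing of central values of
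automorphic $L$-functions and Landau--Siegel zeros}, Israel J. Math.
\textbf{120} (2000), 155--177.

\bibitem{Katz73}
N.~M.~Katz, \emph{$p$-adic properties of modular schemes and modular forms},
Lecture Notes in Math. \textbf{350}, Springer, 1973, 69--190.

\bibitem{Katz76}
N.~M.~Katz, \emph{$p$-adic interpolation of real analytic Eisenstein series},
Ann. of Math. \textbf{104} (1976), 459--571.

\bibitem{KZ}
W.~Kohnen and D.~Zagier, \emph{Values of $L$-series of modular forms at the
center of the critical strip}, Invent. Math. \textbf{64} (1981), 175--198.

\bibitem{KoLo}
V.~A.~Kolyvagin and D.~Yu.~Logachev, \emph{Finiteness of the Shafarevich--Tate
group and the group of rational points for some modular abelian varieties},
Leningrad Math. J. \textbf{1} (1990), 1229--1253.

\bibitem{Kriz}
D.~Kriz, \emph{Generalized Heegner cycles at Eisenstein primes and the Katz
$p$-adic $L$-function}, Algebra Number Theory \textbf{10} (2016), 309--374.

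\bibitem{KL}
D.~Kriz and C.~Li, \emph{Goldfeld's conjecture and congruences between Heegner
points}, Forum Math. Sigma \textbf{7} (2019), e15.

\bibitem{LZZ}
Y.~Liu, S.~Zhang and W.~Zhang, \emph{A $p$-adic Waldspurger formula}, Duke
Math. J. \textbf{167} (2018), 743--833.

\bibitem{LN}
M.~Longo and M.-H.~Nicole, \emph{The $p$-adic variation of the
Gross--Kohnen--Zagier theorem}, Forum Math. \textbf{31} (2019), 1069--1084.

\bibitem{Luo}
W.~Luo, \emph{Nonvanishing of the central $L$-values with large weight}, Adv.
Math. \textbf{285} (2015), 220--234.

\bibitem{OR}
C.~O'Sullivan and M.~S.~Risager, \emph{Non-vanishing of Taylor coefficients and
Poincar\'e series}, Ramanujan J. \textbf{30} (2013), 67--100.

\bibitem{Serre}
J.-P.~Serre, \emph{\OE uvres}, vol.~III, Springer, 1986.

\bibitem{SD}
H.~P.~F.~Swinnerton-Dyer, \emph{On $\ell$-adic representations and congruences
for coefficients of modular forms}, Lecture Notes in Math. \textbf{350},
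Springer, 1973, 1--55.

\bibitem{Tate}
J.~Tate, \emph{The non-existence of certain Galois extensions of $\mathbf Q$
unramified outside $2$}, Contemp. Math. \textbf{174} (1994), 153--156.

\bibitem{Zhang}
S.~Zhang, \emph{Heights of Heegner points on Shimura curves}, Ann. of Math.
\textbf{153} (2001), 27--147.

\end{thebibliography}
\end{document}
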